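# Almost hyperbolic closed minimal submanifolds of round spheres in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and every sufficiently large $\kappa$, we construct closed $n$-manifolds minimally immersed in unit spheres whose sectional curvatures converge uniformly to $-\kappa$. We also show that every closed hyperbolic 3-manifold has finite covers admitting almost homothetic minimal immersions into a round sphere.

## 1. Introduction

Yau [Y, Problem 101] asked whether a round sphere contains a closed minimal surface of negative curvature. There is none in $S^3$ (Lawson [La]), and the curvature cannot be a negative constant (Bryant [Bry]). The best known existence results are the following.

- Song [So] constructed closed branched minimal surfaces in spheres of growing dimension whose curvature tends to $-8$ on average. He also showed that every closed hyperbolic surface has finite covers with almost homothetic *harmonic* immersions into spheres.
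- Ancona, Labourie, Roig-Sanchis and Toulisse [ALRT] answered Yau's question with immersed surfaces whose curvature tends uniformly to $-8$.
- Caniato [Ca] found embedded negatively curved examples in $S^4$.

These results are two-dimensional. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP] raise the higher-dimensional problem: find closed minimal submanifolds of spheres, of dimension $n\ge3$, whose limit geometry is hyperbolic $n$-space. To my knowledge, even one closed example with negative sectional curvature was unknown for $n\geq 3$. We solve the problem in every dimension.

**Theorem A.** *For every $n\ge2$ there is $\kappa_n>0$ with the following property. For every $\kappa\ge\kappa_n$ there is a sequence of closed $n$-manifolds, minimally immersed in unit spheres, whose sectional curvatures converge uniformly to $-\kappa$.*

**Theorem B.** *Let $(M^n,g_0)$ be a closed oriented hyperbolic manifold. Assume that $n\in\{2,3\}$, or that $M$ contains infinitely many closed immersed totally geodesic hypersurfaces. Given $m\ge2$ and $\varepsilon>0$, there are $N$ and $\kappa_0$ with the following property. For every $\kappa\ge\kappa_0$ there is a metric $g$ with $\|g-g_0\|_{C^m}<\varepsilon$ such that a finite cover of $(M,\kappa^{-1}g)$ has an isometric minimal immersion into the unit sphere $S^{2N-1}$.*

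*Moreover, for some metric $g$ with $\|g-g_0\|_{C^m}<\varepsilon$, a finite cover of $(M,g)$ has an isometric minimal immersion into a flat torus.*

Theorem B applies in every dimension, for example to the arithmetic manifolds of the form $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$. It is new also for surfaces: the hyperbolic surface is arbitrary, and the curvature becomes arbitrarily negative in a fixed sphere. We do not claim that the immersions are embeddings, and $N$ and $\kappa_n$ are not explicit.

**Method.** We use the key idea of Heller, Heller and Traizet [HHT]. They work on a fixed quotient and replace the angle of a cyclic symmetry by a real parameter $t$. At $t=0$ their surface collapses to a point, and its blow-up is a periodic minimal surface in Euclidean space. The implicit function theorem gives solutions for small $t$, and these close up at rational $t$.

We carry out this scheme with an elliptic system in place of loop groups (Section 6). The blow-up in [HHT] is Scherk's surface. We need instead a nondegenerate, almost hyperbolic, periodic minimal submanifold. Sections 2–5 build one from harmonic 1-forms on finite covers, in the spirit of Kazhdan's theorem on canonical metrics of Riemann surfaces.

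## 2. Harmonic forms on finite covers

Write $M=\Gamma\backslash\mathbb H^n$, $G=SO_0(n,1)$ and $K=SO(n)$. The oriented frame bundle $\Gamma\backslash G$ carries the Haar measure that projects to volume on $M$. Components of tensors are functions on the frame bundle, and the horizontal left-invariant fields $X_1,\dots,X_n$ give covariant derivatives. We write $v_a=X_av$ and $\alpha_{ab}=X_b\alpha_a$, and we sum over repeated indices $a,b,c$.

For a finite cover $M'\to M$, let $\langle\sigma\rangle$ denote the average of $\sigma$ over the sheets. It is a tensor on $M$, or a function on $\Gamma\backslash G$. Sobolev norms on $M'$ are normalized by
$$\|\sigma\|_s^2=\sum_{i\le s}\int_M\langle|\nabla^i\sigma|^2\rangle,\qquad \|\sigma\|=\|\sigma\|_0 .$$
For $s>n/2$ and tensors $h$ on $M$, we have
$$\|\langle\sigma\otimes\sigma'\rangle\|_s\le C\|\sigma\|_s\|\sigma'\|_s,\quad \|h\otimes\sigma\|_s\le C\|h\|_s\|\sigma\|_s,\quad \|dv\|_s\le C(\|\Delta v\|_{s-1}+\|dv\|).\tag{1}$$
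Here $C$ is independent of the cover: apply the local estimates on each sheet over a fixed finite family of small balls, and average.

Let $\mathcal H_l$ be the space of real spherical harmonics of degree $l$ in $\xi\in S^{n-1}$. For $P\in\mathcal H_l$ write $\xi_aP=m_a^+P+m_a^-P$ with $m_a^\pm P\in\mathcal H_{l\pm1}$. For $l\geq1$ one has $m_a^-P=\partial_aP/(2l+n-2)$. On $\mathcal H_l$ put
$$D_a^+=(l+n-1)m_a^+,\qquad D_a^-=-(l-1)m_a^-,\qquad D_a=D_a^++D_a^- .$$
These operators preserve $\mathcal H=\bigoplus_{l\ge1}\mathcal H_l$. Euler's identity and $\xi_a\xi_a=1$ give, on $\mathcal H_l$,
$$D_a^+D_a^+=0,\qquad D_a^-D_a^+=-c_l^+,\qquad D_a^+D_a^-=-c_l^-,\tag{2}$$
where
$$c_l^+=\frac{l(l+n-1)(l+n-2)}{2l+n-2},\qquad c_l^-=\frac{l(l-1)(l+n-2)}{2l+n-2}.$$

**Lemma 1.** *Each closed and coclosed 1-form $\alpha$ on $\mathbb H^n$ determines functions $\alpha_P$ on $G$, for $P\in\mathcal H$, that are linear in $\alpha$ and $P$ and $G$-equivariant in $\alpha$. They satisfy*
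$$\alpha_{(n-1)\xi_a}=\alpha_a,\qquad X_a\alpha_P=\alpha_{D_aP},\qquad \alpha_P(yk)=\alpha_{kP}(y)\quad(k\in K).$$
*If $y$ is a frame at $x$, then $|\alpha_P(y)|^2\le C_{P,\delta}\int_{B_\delta(x)}|\alpha|^2$.*

*Proof.* Write $\alpha=du$. First suppose that $u$ is the Poisson integral of a smooth function $b$ on the sphere at infinity. Set $u_P(y)=\int b(y\xi)P(\xi)\,d\xi$, so that $u_1=u$. The generator $X_a$ acts on the sphere as the vector field $\nabla\xi_a$, and
$$-\operatorname{div}(P\nabla\xi_a)=(l+n-1)\xi_aP-\partial_aP=D_aP .$$
Hence $X_au_P=u_{D_aP}$, and $\alpha_P=u_P$ satisfies the three identities.

The spaces $D_a^+\mathcal H_l$ span $\mathcal H_{l+1}$. By induction, each $\alpha_P$ is therefore a fixed linear differential expression in $\alpha$. A general harmonic $u$ is the $C^\infty_{\rm loc}$ limit of the partial sums of its spherical harmonic expansion, and these are Poisson integrals. So the identities extend to all $\alpha$. The bound is the interior elliptic estimate. ∎

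**Definition.** An *admissible sequence* consists of connected finite covers $M_j\to M$ and harmonic 1-forms $\alpha=\alpha^{(j)}$ on $M_j$, with cyclic period groups and $\|\alpha\|^2=n\operatorname{Vol}M$, such that:

- **(A1)** For all $P,Q\in\mathcal H$, the function $\langle\alpha_P\alpha_Q\rangle$ converges weakly on $\Gamma\backslash G$ to a constant $B(P,Q)$.
- **(A2)** There are $\chi_j:M_j\to[0,1]$ with $\sup|d\chi_j|\to0$ and $\|(1-\chi_j)\alpha\|\to0$, and a constant $C$ independent of $j$, such that
$$\inf_{c\in\mathbb R}\|(v-c)1_{\operatorname{supp}\chi_j}\|\le C\|dv\|\qquad\text{for all }v\in H^1(M_j).$$

We usually omit the index $j$ on $\alpha$. By Lemma 1, all derivatives of $\langle\alpha_P\alpha_Q\rangle$ are bounded uniformly in $j$. So the convergence in (A1) holds in $C^\infty$, and every norm $\|\alpha\|_s$ is bounded.

It follows that $B$ is $K$-invariant and that each $D_a$ is skew for $B$. By Schur's lemma the $\mathcal H_l$ are $B$-orthogonal, and on $\mathcal H_l$ the form $B$ is $b_l$ times the $L^2$ product. Skewness gives $(l+n-1)b_{l+1}=lb_l$. The normalization of $\alpha$ makes the functions $(n-1)\xi_a$ orthonormal for $B$. Thus $B$ is an inner product on $\mathcal H$, and we use it from now on. We have $(D_a^+)^*=-D_a^-$. Since $c_1^+=n-1$,
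$$\langle\alpha_a\alpha_b\rangle\to\delta_{ab},\qquad \langle\alpha_a\alpha_{bc}\rangle\to0,\qquad \langle\alpha_{ab}\alpha_{cb}\rangle\to(n-1)\delta_{ac}.\tag{3}$$

## 3. Existence of admissible sequences

### 3.1. Hecke covers

For Theorem A we use three known results.

1. In every dimension there is a cocompact torsion-free congruence lattice $\Gamma\subset G$, defined by a quadratic form over a totally real field, with $b_1(M)>0$ (Millson [Mi]).
2. The first nonzero Laplace eigenvalues of the congruence covers of $M$ have a positive lower bound (Burger–Sarnak [BS], Clozel [Cl]).
3. Let $\gamma_j\in G$ be rational elements such that the index of $\Gamma_j=\Gamma\cap\gamma_j^{-1}\Gamma\gamma_j$ in $\Gamma$ tends to infinity. Then the associated normalized Hecke operators, applied to a continuous function on $\Gamma\backslash G$, converge pointwise to its mean (Eskin–Oh [EO]).

Such $\gamma_j$ exist because rational elements are dense in $G$. Put $M_j=\Gamma_j\backslash\mathbb H^n$. Besides the natural covering, there is a second covering $\phi_j:M_j\to M$, induced by $\gamma_j$. The Hecke operator is $F\mapsto\langle\phi_j^*F\rangle$. It commutes with right translations, so
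$$\langle\phi_j^*F\rangle\to\operatorname{mean}(F)\quad\text{in }C^\infty,\qquad F\in C^\infty(\Gamma\backslash G).\tag{4}$$

Choose a harmonic form $\alpha^0$ on $M$ with cyclic period group and $\|\alpha^0\|^2=n\operatorname{Vol}M$. Then $\alpha^{(j)}=\phi_j^*\alpha^0$ is admissible: (A1) follows from (4), and (A2) holds with $\chi_j=1$.

### 3.2. Almost geodesic hypersurfaces

Let $M$ be as in Theorem B. It contains closed connected two-sided immersed hypersurfaces $S_j$ such that:

- their principal curvatures are bounded in absolute value by $\epsilon_j\to0$;
- their tangent hyperplanes equidistribute in the Grassmann bundle of $M$;
- each $\pi_1S_j$ is separable in $\Gamma$, that is, an intersection of finite-index subgroups.

For $n=2$, closed geodesics approximate Liouville measure (Sigmund [Si]), and finitely generated subgroups are separable (Scott [Sc]).

For $n=3$, Al Assal [AA, Theorem 1.1], building on Kahn–Marković, gives connected equidistributing minimal surfaces whose quasi-Fuchsian constants tend to 1. Their principal curvatures tend to zero by Seppi [Se]. Finitely generated subgroups are separable by Agol [Ag].

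For $n\geq3$, distinct closed totally geodesic hypersurfaces equidistribute by Mozes–Shah [MS]. In this case we take $\pi_1S_j$ to be the stabilizer of a spacelike vector $e$. It is separable because an inequality $\gamma e\ne e$ survives in a finite quotient of the finitely generated ring generated by the entries of $\Gamma$ and $e$.

Fix $S=S_j$ with $\epsilon=\epsilon_j$ small, and put $H=\pi_1S$. A lift $\widetilde S\subset\mathbb H^n$ is properly embedded, and its normal exponential map is a diffeomorphism $\widetilde S\times\mathbb R\to\mathbb H^n$ (Epstein [Ep]). The signed distance $r$ and the volume density $J$ satisfy, uniformly in $r$,
$$\nabla^2r=\tanh r\,(g_0-dr^2)+O(\epsilon),\qquad J=(1+O(\epsilon))\cosh^{n-1}r.\tag{5}$$
In particular $\operatorname{div}(\tanh r\,\partial_r)\ge\frac12$. Integration by parts gives
$$\int u^2\le16\int|du|^2\tag{6}$$
for compactly supported $u$ on $S'\times\mathbb R$, where $S'$ is any cover of $S$.

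**Lemma 2.** *For every $R$ there are connected finite covers $M'\to M$ and $S'\to S$ such that the collar $C_R=S'\times[-R,R]$ lifts to an embedded collar in $M'$, and*
$$\inf_c\int_{C_R}(v-c)^2\le256\int_{M'}|dv|^2\qquad\text{for all }v\in H^1(M').$$

*Proof.* Let $U_R=\{|r|\le R\}\subset\mathbb H^n$. Only finitely many double cosets $H\gamma H$ satisfy $\gamma U_R\cap U_R\ne\emptyset$. By separability there is a finite-index subgroup $\Gamma(R)\supset H$ in which this happens only for $\gamma\in H$.

We now use dual graphs, as in Lubotzky [Lu]. The $\Gamma(0)$-translates of $\widetilde S$ are disjoint. Let $\mathcal T$ be their dual tree. It has no leaves, since every point of $\mathbb H^n$ lies within bounded distance of a translate. If $\mathcal T$ were a line, then $H$ would be the kernel of the action. It would then be a nontrivial normal subgroup of a lattice and have full limit set. This is impossible, because $H$ preserves the proper convex set $U_1$. So some vertex has degree at least 3.

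For a normal finite-index subgroup $\Lambda\subset\Gamma(0)$, let $N_\Lambda$ be the subgroup generated by its vertex stabilizers. Then $\Lambda/N_\Lambda$ is the free group $\pi_1(\Lambda\backslash\mathcal T)$. By separability we can choose $\Lambda=\Lambda_1$ so that finitely many prescribed edges remain distinct in the quotient. We can therefore arrange that all vertices of $\Lambda_1\backslash\mathcal T$ have degree at least 2 and that one has degree at least 3. Then $\Lambda_1/N_{\Lambda_1}$ is nonabelian free. By Brooks' theorem on nonamenable covers [Br1], the spectrum of $N_{\Lambda_1}\backslash\mathbb H^n$ is bounded below by some $\lambda>0$.

Put $R'=R+\lambda^{-1/2}$, choose such a subgroup $\Lambda\subset\Lambda_1\cap\Gamma(R')$, and let $X=N_\Lambda\backslash\mathbb H^n$. Since $N_\Lambda\subset N_{\Lambda_1}$, and the bottom of the spectrum cannot decrease in a cover, the spectrum of $X$ is also bounded below by $\lambda$. Let $S'=(H\cap\Lambda)\backslash\widetilde S$. Since $H\cap\Lambda\subset N_\Lambda$, the collar $C_{R'}$ embeds in both $\Lambda\backslash\mathbb H^n$ and $X$. Apply (6) after cutting off linearly between $|r|=R$ and $|r|=R'$. This gives
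$$\int_{C_R}u^2\le64\int_X|du|^2\tag{7}$$
for compactly supported $u$ on $X$.

The nonabelian free group $\Lambda/N_\Lambda$ is isomorphic to a finite-index subgroup of $SL_2(\mathbb Z)$. By Selberg's theorem it has a chain of normal finite-index subgroups, with trivial intersection, whose quotients form an expander family. The corresponding finite covers $M'$ have first eigenvalue at least some $\lambda'>0$ (Brooks [Br2]).

Choose a compactly supported $\eta:X\to[0,1]$ with $\eta=1$ on $C_R$ and $|d\eta|^2\le\lambda'$. Go far enough along the chain that $\operatorname{supp}\eta$ embeds in $M'$. If $v$ has mean zero on $M'$, then $\int|d(\eta v)|^2\le4\int|dv|^2$. Now apply (7) to $\eta v$. ∎

**Proposition 3.** *Every $M$ as in Theorem B has an admissible sequence.*

*Proof.* Apply Lemma 2 to $S_j$ with $R=2j$, obtaining $M_j$ and $S_j'$. Let $\zeta_j(r)$ be a cutoff with uniformly bounded derivative, equal to 1 for $|r|\le j-1$ and to 0 for $|r|\ge j$. The form
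$$\omega=\zeta_j(r)\cosh^{1-n}(r)\,dr,$$
extended by zero to $M_j$, is closed. Its periods are a fixed multiple of intersection numbers with $S_j'$. By (5), the ratio $\int|\omega|^2/|S_j'|$ has a positive limit, and $\int|\operatorname{div}\omega|^2=o(|S_j'|)$.

Let $\alpha'=\omega-dv$ be the harmonic representative. For every constant $c$ we have $\int|dv|^2=-\int(v-c)\operatorname{div}\omega$. Lemma 2 therefore gives
$$\int_{M_j}|\alpha'-\omega|^2=o(|S_j'|).\tag{8}$$
Let $\alpha$ be the normalized multiple of $\alpha'$. Then (A2) holds with $\chi_j$ decreasing linearly from 1 to 0 as $|r|$ goes from $j$ to $2j$.

It remains to prove (A1). Let $O_j$ be the set of frames along $S_j'$ whose last vector is normal, with its natural measure $do$ of mass $2|S'_j|$. These frames equidistribute in $\Gamma\backslash G$. For fixed $R$, the map
$$O_j\times[0,R]\times K\ni(o,r,k)\longmapsto o\,e^{rX_n}k$$
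carries $J\,do\,dr\,dk$ to Haar measure on the frames over $C_R$.

Let $\omega^\infty=\cosh^{1-n}(r)\,dr$ be the corresponding form for the totally geodesic hyperplane normal to the last vector of the base frame. It is closed and coclosed. By (5), the form $\omega$, seen from the frame $o$, converges on compact sets to $\pm\omega^\infty$, uniformly in $o$. The sign is that of the normal. By (8) and the estimate in Lemma 1,
$$\alpha'_P(o\,e^{rX_n}k)\mp\omega_P^\infty(e^{rX_n}k)\longrightarrow0$$
in mean square. Hence, for continuous $F$ on $\Gamma\backslash G$,
$$\frac1{|S_j'|}\int_{\text{frames over }C_R}F\alpha'_P\alpha'_Q\longrightarrow2\operatorname{mean}(F)\int_0^R\!\!\int_K(\omega^\infty_P\omega^\infty_Q)(e^{rX_n}k)\cosh^{n-1}r\,dk\,dr .$$
By Lemma 1 and (8), the remaining frames contribute $O(e^{-(n-1)R})+o(1)$. Letting $R\to\infty$ proves (A1). ∎

## 4. A stability inequality

Fix any admissible sequence. In the next lemma, $\|dV\|^2-2\|w\|^2$ plays the role of the second variation of volume along a normal field.

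**Lemma 4.** *Let $V=V^{(j)}$ be bounded in $H^1(M_j)$, and put $w_{ab}=\langle V\alpha_{ab}\rangle$. Suppose that $\|\langle V\alpha\rangle\|\to0$ and $\limsup(\|dV\|^2-2\|w\|^2)\le0$. Then $\|w\|\to0$.*

*Proof.* Define functions $V^l,W_a^l:\Gamma\backslash G\to\mathcal H_l$ by
$$B(V^l,P)=\langle V\alpha_P\rangle,\qquad B(W_a^l,P)=\langle V_a\alpha_P\rangle\qquad(P\in\mathcal H_l),$$
and set $V^0=0$. By (A1) and Bessel's inequality, for each fixed $l_0$,
$$\sum_{l\le l_0}\|V^l\|^2\le(1+o(1))\|V\|^2,\qquad \sum_{l\le l_0}\|W^l\|^2\le(1+o(1))\|dV\|^2.\tag{9}$$
We have $w_{ab}=-B(D_b^-V^2,(n-1)\xi_a)$, so $\|w\|^2=c_2^-\|V^2\|^2$.

Pass to a subsequence along which $x_l=\lim_j\|V^l\|$ exists for every $l$. Then $x_1=0$ and $\sum x_l^2<\infty$. It suffices to show that $x_2=0$.

Lemma 1 and the skewness of $D_a$ give the exact identity
$$X_aV^l=W_a^l-D_a^+V^{l-1}-D_a^-V^{l+1}.$$
The function $X_aB(D_a^+V^l,V^{l+1})$ has integral zero. Using (2), we obtain
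$$c_l^+\|V^l\|^2-c_{l+1}^-\|V^{l+1}\|^2=\int B(W_a^{l+1},D_a^+V^l)-\int B(W_a^l,D_a^-V^{l+1}).\tag{10}$$

Inside $\mathbb R^n\otimes\mathcal H_l$, the subspaces $\{(D_a^+P)_a\}$ and $\{(D_a^-Q)_a\}$ are orthogonal, because $D_a^+D_a^+=0$. Let $W_+^l$ and $W_-^l$ be the projections of $W^l$ onto them. Define the continuous function
$$F(p,q)=\frac{(p^2-q^2)^2}{p^2+q^2},\qquad F(0,0)=0 .$$
The Cauchy–Schwarz inequality in (10) gives
$$F\Big(\sqrt{c_l^+}\,\|V^l\|,\ \sqrt{c_{l+1}^-}\,\|V^{l+1}\|\Big)\le\|W_+^{l+1}\|^2+\|W_-^l\|^2 .$$
Put $p_l=\sqrt{c_l^+}\,x_l$ and $q_l=\sqrt{c_{l+1}^-}\,x_{l+1}$. Sum over finitely many $l$, let $j\to\infty$, and use (9) and the hypothesis. This yields $\sum_{l\ge1}F(p_l,q_l)\le2c_2^-x_2^2$. Since $x_1=0$, the first term equals $c_2^-x_2^2$. Therefore
$$\sum_{l\ge2}(p_l-q_l)^2\le\sum_{l\ge2}F(p_l,q_l)\le c_2^-x_2^2.\tag{11}$$

On the other hand, $c_{l+1}^-\le\frac12l(l+n-1)\le c_l^+$, and
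$$\sum_{l\ge2}\frac1{c_l^+}=\sum_{l\ge2}\Big(\frac1{l(l+n-1)}+\frac1{(l+n-1)(l+n-2)}\Big)\le\frac12+\frac1n=\frac1{c_2^-}.$$
Since $x_l\to0$, it follows that
$$x_2=\sum_{l\ge2}(x_l-x_{l+1})\le\sum_{l\ge2}\frac{p_l-q_l}{\sqrt{c_l^+}}\le\Big(\frac1{c_2^-}\sum_{l\ge2}(p_l-q_l)^2\Big)^{1/2}.\tag{12}$$
So equality holds throughout (11) and (12).

Suppose $x_2>0$. Equality in Cauchy–Schwarz forces $p_l>q_l$ for all $l\ge2$. In particular $x_3>0$, so $p_2>q_2>0$. But then $F(p_2,q_2)>(p_2-q_2)^2$, which contradicts equality in (11). ∎

For a symmetric 2-tensor $h$ and a 1-form $Y$ on $M$, put
$$\hat h=h-\tfrac12(\operatorname{tr}h)g_0,\quad \beta h=\operatorname{div}\hat h,\quad (LY)_{ab}=Y_{ab}+Y_{ba},\quad \mathcal Q(h)=\tfrac12\int_M\hat h\cdot h .$$
The Ricci identity gives
$$\beta L=-(\nabla^*\nabla+n-1),\qquad \mathcal Q(LY)=\|\nabla Y\|^2+(n-1)\|Y\|^2.\tag{13}$$

**Lemma 5.** *Let $u=u^{(j)}$ be bounded in $H^1(M_j)$. Suppose that $\langle\alpha\otimes du+du\otimes\alpha\rangle\to\tau$ in $L^2(M)$ and that $\limsup\|du\|^2\le\mathcal Q(\tau)$. Then $\tau=LY$ for some $Y\in H^1$.*

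*Proof.* Put $Y=\langle u\alpha\rangle$ and $V=u-Y_a\alpha_a$. Both are bounded in $H^1$. By (3), $\langle V\alpha\rangle\to0$ in $H^1$. The tensor $w=\langle V\nabla\alpha\rangle$ is symmetric and trace-free, and $\langle\alpha_aV_b\rangle=-w_{ab}+o(1)$ in $L^2$. With (3), this gives $\tau=LY-2w+o(1)$. Hence
$$\mathcal Q(\tau)=\mathcal Q(LY)-2\int w\cdot LY+2\|w\|^2+o(1).$$
By (3) and (13), $\|d(Y_a\alpha_a)\|^2=\mathcal Q(LY)+o(1)$. Integrating the second term below by parts, and using $\alpha_{abb}=-(n-1)\alpha_a$, we find
$$\int\big\langle V_b\,(Y_{ab}\alpha_a+Y_a\alpha_{ab})\big\rangle=-\int w\cdot LY+o(1).$$
Consequently
$$\|du\|^2-\mathcal Q(\tau)=\|dV\|^2-2\|w\|^2+o(1).$$
Lemma 4 gives $w\to0$. A weak $H^1$ limit of the forms $Y$ now satisfies $LY=\tau$. ∎

## 5. The periodic minimal submanifold

Fix $m\geq2$ and an integer $s>n/2+m+2$. We use the standard Bianchi gauge. By (13), the space of $H^s$ symmetric tensors on $M$ splits as $\mathcal S\oplus L(H^{s+1})$, where $\mathcal S=\ker\beta$. Let $\operatorname{pr}=1-L(\beta L)^{-1}\beta$ be the projection onto $\mathcal S$. It is bounded in every Sobolev norm, and $g_0\in\mathcal S$.

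Write $\beta_gh=\operatorname{div}_gh-\frac12d\operatorname{tr}_gh$. For $g$ in a fixed $H^s$ neighbourhood of $g_0$, the operator $\beta_gL:H^{s+1}\to H^{s-1}$ is invertible. Since $\beta_gg=0$, for such $g$ we have
$$g=\operatorname{pr}T\ \text{ and }\ \beta_gT=0\quad\Longrightarrow\quad T=g.\tag{14}$$

Let $\theta_g$ be the $g$-harmonic form on $M_j$ cohomologous to $\alpha$. For $g\in\mathcal S$ near $g_0$, define
$$T_j(g)=\langle\theta_g\otimes\theta_g\rangle,\qquad \Phi_j(g)=g-\operatorname{pr}T_j(g)\in\mathcal S.$$

Let $\Pi$ be the $L^2(g_0)$ projection onto exact 1-forms on $M_j$. By (1), it is bounded on $H^s$ uniformly in $j$. In $g_0$-orthonormal frames put $A(g)=\sqrt{\det g}\;g^{-1}$. Harmonicity means $\Pi A(g)\theta_g=0$, so
$$\theta_g=\big(1+\Pi(A(g)-1)\big)^{-1}\alpha .$$
Thus the maps $\Phi_j$ are smooth on a fixed ball about $g_0$, with derivatives bounded uniformly in $j$. By (3), $\Phi_j(g_0)\to0$. Since $DA(g_0)h=-\hat h$,
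$$DT_j(g_0)h=\langle\alpha\otimes dv+dv\otimes\alpha\rangle,\qquad\text{where }dv=\Pi(\hat h\alpha).\tag{15}$$

**Proposition 6.** *For large $j$, the operator $D\Phi_j(g_0):\mathcal S\to\mathcal S$ is invertible, and its inverse is bounded uniformly in $j$.*

*Proof.* We first show that
$$\|\operatorname{pr}DT_j(g_0)h\|_{s+1}\le C\|h\|_s.\tag{16}$$
Take a partition of unity $(\eta_U)$ subordinate to small balls $U\subset M$. On each sheet over $U$, subtract from $v$ its mean on that sheet, and call the result $v_U$. Its normalized $H^{s+1}$ norm is at most $C\|h\|_s$. We have
$$DT_j(g_0)h=L\Big(\sum_U\eta_U\langle v_U\alpha\rangle\Big)-\sum_U\big\langle v_U\,L(\eta_U\alpha)\big\rangle .$$
The projection kills the first term, and (1) bounds the second in $H^{s+1}$. This proves (16). In particular, $D\Phi_j(g_0)$ is Fredholm of index zero.

Suppose the proposition fails. Along a subsequence there are then $h_j\in\mathcal S$ with $\|h_j\|_s=1$ and $D\Phi_j(g_0)h_j\to0$. By (16), we may assume that $h_j\to h\ne0$ in $H^s$. We may also assume that $\tau_j=DT_j(g_0)h_j$ converges to some $\tau$, weakly in $H^s$ and strongly in $L^2$. Then $\operatorname{pr}\tau=h$, so $\tau=h+LZ$ for some $Z$.

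Let $v^{(j)}$ correspond to $h_j$ in (15). Since $\beta h=0$, we have $\int\hat h\cdot LZ=0$. Hence
$$\|dv^{(j)}\|^2=\tfrac12\int\hat h_j\cdot\tau_j\longrightarrow\mathcal Q(h)\le\mathcal Q(h)+\mathcal Q(LZ)=\mathcal Q(\tau).$$
By (A2) there are constants $c_j$ such that $u=\chi_j(v^{(j)}-c_j)$ is bounded in $H^1$ and $\|du-\chi_jdv^{(j)}\|\to0$. So $\limsup\|du\|^2\le\mathcal Q(\tau)$.

By (1), the functions $\langle|\alpha|^2\rangle$ and $\langle|dv^{(j)}|^2\rangle$ are uniformly bounded. Also $\|(1-\chi_j)\alpha\|\to0$. Cauchy–Schwarz over the sheets therefore gives $\langle\alpha\otimes du+du\otimes\alpha\rangle\to\tau$ in $L^2$.

Lemma 5 now yields $\tau=LY$. Then $\beta L(Y-Z)=\beta h=0$, so $Y=Z$ by (13). Thus $h=0$, a contradiction. ∎

We use the inverse function theorem in the following quantitative form. Suppose that maps $\Psi_j$ between Banach spaces have uniformly bounded second derivatives on balls of fixed radius about points $z_j$. If $D\Psi_j(z_j)^{-1}$ is uniformly bounded and $\Psi_j(z_j)\to0$, then for large $j$ there is a zero of $\Psi_j$ at distance $o(1)$ from $z_j$, at which $D\Psi_j$ is invertible.

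We obtain metrics $g_j\to g_0$ in $H^s$ with $\Phi_j(g_j)=0$ and $D\Phi_j(g_j)$ invertible. A $g$-harmonic form $\theta$ satisfies $\beta_g(\theta\otimes\theta)=0$. So (14) gives
$$\langle\theta_{g_j}\otimes\theta_{g_j}\rangle=g_j.$$

Let $N$ be the degree of $M_j\to M$, and let $\delta_1,\dots,\delta_N$ represent $\pi_1M_j\backslash\Gamma$. Primitives of the forms $N^{-1/2}\delta_i^*\theta_{g_j}$ define a harmonic isometric immersion $(\mathbb H^n,g_j)\to\mathbb R^N$, which is therefore minimal. Its periods on the Galois closure of $M_j$ lie in a lattice. This gives the minimal immersion into a flat torus in Theorem B.

The immersion is smooth. Indeed, it is $C^3$, so its image is locally a smooth minimal submanifold. The condition $\beta g_j=0$ says that the immersion is a harmonic map from $(\mathbb H^n,g_0)$ into that submanifold, and elliptic regularity applies. The same argument applies to the immersions below.

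## 6. From $t=0$ to the sphere

Let $\varphi$ be a primitive of $\alpha$ on $\mathbb H^n$. For a real parameter $t$ and real functions $v,\rho$ on $M_j$, put
$$\psi=1+t^2\rho+itv,\qquad f=e^{it\varphi}\psi,\qquad \mathbf f=N^{-1/2}(f\circ\delta_1,\dots,f\circ\delta_N):\mathbb H^n\to\mathbb C^N .$$
Then $df=te^{it\varphi}(i\theta+t\sigma)$, where
$$\theta=\alpha+dv+t^2\rho\alpha,\qquad \sigma=d\rho-v\alpha .$$
Thus $|\mathbf f|^2=\langle|\psi|^2\rangle$, and $\mathbf f$ pulls the Euclidean metric back to $t^2T$, where
$$T=\langle\theta\otimes\theta+t^2\sigma\otimes\sigma\rangle .$$
Set $\mathcal E=\operatorname{tr}_gT/\langle|\psi|^2\rangle$, a function on $M$.

The unknowns are a metric $g\in\mathcal S$, functions $v,\rho\in H^{s+1}(M_j)$ of $g_0$-mean zero, and real numbers $\mu,\nu$. Consider the system
$$\begin{aligned}
g-\operatorname{pr}T&=0,\\
\operatorname{div}_g\theta+t^2g(\alpha,\sigma)-t^2(\nu-\mathcal E)v-\mu(1+t^2\rho)&=0,\\
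\operatorname{div}_g\sigma-g(\alpha,\theta)-(\nu-\mathcal E)(1+t^2\rho)+\mu v&=0.
\end{aligned}\tag{17}$$
Its left side takes values in $\mathcal S\times H^{s-1}\times H^{s-1}$. It is smooth in all variables, including at $t=0$. For $t\ne0$ the last two equations are equivalent to
$$\Delta_gf=\big(t^2(\nu-\mathcal E)+it\mu\big)f.\tag{18}$$

**Lemma 7.** *Take a solution of (17) with $t\ne0$ and with $g$ in the neighbourhood where (14) holds. Then $|\mathbf f|$ is constant, and $\mathbf f/|\mathbf f|$ is a minimal immersion into $S^{2N-1}$ with induced metric $t^2g/|\mathbf f|^2$. If the periods of $t\alpha$ lie in $2\pi\mathbb Q$, it descends to a finite cover of $M$.*

*Proof.* Since $g$ and $\mathcal E$ are $\Gamma$-invariant, every component of $\mathbf f$ satisfies (18). Pair this equation with $\bar{\mathbf f}$. The result is $\Gamma$-invariant, and integration by parts on $(M,g)$ gives $(t^2\nu+it\mu)\int|\mathbf f|^2=0$. So $\mu=\nu=0$. Next,
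$$\tfrac12\Delta_g|\mathbf f|^2=t^2\big(\operatorname{tr}_gT-\mathcal E|\mathbf f|^2\big)=0,$$
so $|\mathbf f|$ is constant. Hence $\mathbf f$ is a $g$-harmonic map into a sphere, and
$$t^2\beta_gT=\operatorname{Re}\big(\Delta_g\mathbf f\cdot d\bar{\mathbf f}\big)=0 .$$
By (14), $T=g$. A homothetic harmonic map is a minimal immersion.

If the periods of $t\alpha$ lie in $2\pi\mathbb Q$, then $f$ transforms under $\pi_1M_j$ by a character of finite order. The normal core in $\Gamma$ of the kernel of this character has finite index and leaves $\mathbf f$ invariant. ∎

**The linearization at $t=0$.** At $t=0$ the first two equations of (17) are
$$g=\operatorname{pr}\langle(\alpha+dv)\otimes(\alpha+dv)\rangle,\qquad \operatorname{div}_g(\alpha+dv)=\mu .$$
They do not involve $(\rho,\nu)$. The third equation has the form $\Delta_g\rho-\nu=\text{(an expression in }g,v,\mu)$.

The map $(v,\mu)\mapsto\Delta_gv-\mu$ is an isomorphism onto $H^{s-1}$, because $M_j$ is connected. At a point where $\alpha+dv=\theta_g$ and $\mu=0$, eliminating $(v,\mu)$ turns the linearized first equation into $D\Phi_j(g)$. So at such a point, the linearization of (17) reduces to a block triangular operator with diagonal blocks
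$$D\Phi_j(g),\qquad (v,\mu)\mapsto\Delta_gv-\mu,\qquad (\rho,\nu)\mapsto\Delta_g\rho-\nu.\tag{19}$$

### Proof of Theorem B

Take the sequence from Proposition 3. Fix $j$ so large that Section 5 applies and $\|g_j-g_0\|_{C^m}<\varepsilon/2$. This fixes $N$.

At $t=0$, the system (17) has a solution with $g=g_j$, $\alpha+dv=\theta_{g_j}$ and $\mu=0$; the third equation determines $(\rho,\nu)$. All three blocks in (19) are invertible. The implicit function theorem gives solutions for all small $t$, with $g(t)\to g_j$ and $|\mathbf f|\to1$ as $t\to0$.

Let $\varpi\mathbb Z$, with $\varpi>0$, be the period group of $\alpha$. Given a large $\kappa$, let $k$ be an integer nearest to $2\pi\sqrt\kappa/\varpi$, and put $t=2\pi/(\varpi k)$. Lemma 7 gives a minimal immersion of a finite cover of $M$ into $S^{2N-1}$. Its induced metric is $\kappa^{-1}g$, where $g=\kappa t^2g(t)/|\mathbf f|^2$. This metric $g$ tends to $g_j$ as $\kappa\to\infty$. The statement about flat tori was proved in Section 5. ∎

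### Proof of Theorem A

Take the Hecke sequence of Section 3.1. We now fix $t$ and let $j\to\infty$.

*Approximate solutions.* For small $t$, the lowest eigenvalue $\lambda(t)$ of $(d+it\alpha^0)^*(d+it\alpha^0)$ on $(M,g_0)$ is simple. Its eigenfunction $\psi_t$ of mean 1 depends analytically on $t$ and satisfies $\psi_{-t}=\bar\psi_t$. Hence
$$\psi_t=1+t^2\rho_t+itv_t,$$
where $\rho_t$ and $v_t$ are real, have mean zero, and are smooth in $t$. Since $\alpha^0$ is harmonic, $v_0=0$ and $\lambda(t)=nt^2+O(t^4)$. Put
$$b_t=\operatorname{mean}|\psi_t|^2,\qquad a_t=\frac{\lambda(t)\,b_t}{nt^2}=1+O(t^2).$$
Consider the point
$$z_j(t)=(g,v,\mu,\rho,\nu)=(a_tg_0,\ \phi_j^*v_t,\ 0,\ \phi_j^*\rho_t,\ 0).$$
At this point $\Delta_gf=-(\lambda(t)/a_t)f=-t^2(n/b_t)f$. For fixed $t\neq0$, (4) gives
$$T\to a_tg_0,\qquad \langle|\psi|^2\rangle\to b_t,\qquad \mathcal E\to n/b_t$$
in $C^\infty$. Comparing with (18), the left side of (17) at $z_j(t)$ tends to zero.

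*Uniform estimates.* The forms $\alpha=\phi_j^*\alpha^0$ and their derivatives are pointwise bounded, uniformly in $j$. Outside the brackets $\langle\,\cdot\,\rangle$, the unknowns $v,\rho$ and their derivatives are multiplied in (17) only by $\alpha$ and its derivatives, by real numbers, and by tensors on $M$. Inside the brackets they occur at most quadratically. By (1), for small $t$ the system has uniformly bounded first and second derivatives, in the unknowns and in $t$, on a fixed ball about $z_j(0)$.

At $t=0$ and $z_j(0)$, the blocks (19) have uniformly bounded inverses. For the first block this is Proposition 6. For the other two it follows from the uniform spectral gap of the congruence covers $M_j$, together with (1). Moreover $\|z_j(t)-z_j(0)\|\le C|t|$. So there is $t_0>0$, independent of $j$, such that the linearization at $z_j(t)$ has uniformly bounded inverse for $0<t<t_0$ and large $j$. We also take $t_0$ so small that $a_tg_0$ lies in the neighbourhood where (14) holds.

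*Conclusion.* Fix $t\in(0,t_0)$ such that $t\alpha^0$ has periods in $2\pi\mathbb Q$. The quantitative inverse function theorem gives exact solutions of (17) at distance $o(1)$ from $z_j(t)$. By Lemma 7 they are minimal immersions of closed manifolds into unit spheres. The induced metrics descend to $M$ and converge in $C^2$ to
$$\frac{t^2a_t}{b_t}\,g_0=\frac{\lambda(t)}n\,g_0 .$$
Their sectional curvatures therefore converge uniformly to $-n/\lambda(t)$.

The allowed values of $t$ are dense in $(0,t_0)$. The function $\lambda$ is continuous and positive there, and it tends to 0 as $t\to0$. Hence the numbers $n/\lambda(t)$ are dense in some half-line $[\kappa_n,\infty)$. A diagonal argument gives every $\kappa\ge\kappa_n$. ∎
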